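\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Waff}{W_{\mathrm{aff}}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
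\newtheorem*{thma}{Theorem A}
\newtheorem*{thmap}{Theorem A$'$}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\title[The Verschiebung for principal bundles]{The degree of the Verschiebung for principal bundles\\ and the homology of the affine Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a smooth projective curve in characteristic $p$. Frobenius pull-back defines a generically finite map between moduli stacks of principal $G$-bundles, the generalized Verschiebung. We compute its degree for every connected reductive group, every curve, and every very good prime. For a simple group of rank $r$ the answer is a Verlinde formula. Its fusion ring is a quotient of dimension $p^r$ of the homology of the affine Grassmannian, with basis the Chern--Schwartz--MacPherson classes of the Schubert cells. In particular the degree does not depend on the curve, and it is a quasi-polynomial in $p$ for large $p$.
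\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth connected projective curve of genus $g$ over an algebraically closed field $k$ of characteristic $p>0$, and let $F:C\to C'$ be the relative Frobenius. For a connected reductive group $G$, pull-back of principal bundles gives the \emph{generalized Verschiebung}
\[V=F^*:\Bun_G(C')\to\Bun_G(C).\]
A connection is called \emph{dormant} if its $p$-curvature vanishes. By Cartier descent \cite[Theorem 5.1]{Ka}, the fibre of $V$ over $E$ is the scheme of dormant connections on $E$. We write $\deg V$ for its length when $E$ is general in the neutral component. For $G=SL_n$ with $p\nmid n$ and $g\ge2$, this is the degree of the induced rational map between moduli spaces of stable bundles.

For $G=\GG_m$ one recovers the Verschiebung of the Jacobian, so
\begin{equation}\label{eq:torus}
\deg V=p^g .
\end{equation}
For nonabelian $G$, Frobenius pull-back does not preserve semistability, and the map on moduli spaces has a base locus. Osserman \cite{Os} and Lange and Pauly \cite{LP} analysed this locus for $G=SL_2$ on a general curve of genus two, and found for odd $p$ that
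\begin{equation}\label{eq:genus2}
\deg V=\frac{p^3+2p}{3}.
\end{equation}
Still for $SL_2$, Hoshi and Wakabayashi \cite{HW} gave an upper bound in higher genus. Kondo and Wakabayashi \cite{KW} then computed the degree on a general curve of any genus by counting dormant opers, and showed that it is a quasi-polynomial in $p$. Zhang \cite{Zh} showed that it is a polynomial. As Pham and Pauly note \cite{PP}, these results leave out the special curves. We know of no earlier formula in genus $g\ge2$ for a simple group of rank greater than one.

Our main result is a formula for all groups and all curves. Assume that $G$ is simple and simply connected of rank $r$; general reductive groups are treated in Corollary \ref{cor:reductive}. Throughout, $p$ is \emph{very good} for $G$. This means $p\nmid n$ for $SL_n$, $p>2$ in types $B,C,D$, $p>5$ in type $E_8$, and $p>3$ in the other exceptional types. We make no claim at the remaining primes.

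Fix a maximal torus and a Borel subgroup $T\subset B\subset G$. Let $X$ be the coroot lattice, $W$ the Weyl group, and $w_0$ its longest element. Put $\lambda^*=-w_0\lambda$. Let $\Gr$ be the affine Grassmannian of the complex group with the same root system, and let
\[\sH=H_*(\Gr,\QQ)\]
with the Pontryagin product. This is a commutative ring. The Iwahori orbits in $\Gr$ are indexed by $X$, and their Chern--Schwartz--MacPherson classes $b_\lambda$ form a basis of $\sH$ with $b_0=1$. Definition \ref{def:b} gives the $b_\lambda$ and their products explicitly in terms of the root system. The prime enters only through the linear form $\varepsilon$ and the element $h$ defined by
\[
\varepsilon(b_\lambda)=\begin{cases}1&\lambda\in pX,\\0&\lambda\notin pX,\end{cases}
\qquad\qquad
h=\sum_{\nu}b_\nu\, b_{\nu^*},
\]
where $\nu$ runs over any set of representatives of $X/pX$.

\begin{thma}
The elements $b_\lambda-b_{\lambda+p\nu}$, for $\lambda,\nu\in X$, span an ideal of $\sH$. For every smooth curve of genus $g$,
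\[\deg V=\varepsilon(h^g).\]
\end{thma}

We write $\sH_p$ for the quotient by this ideal. It has basis $b_\mu$, $\mu\in X/pX$, and the formula can be evaluated there.

The proof requires a version with poles. A \emph{parabolic bundle} on a pointed curve $(C;x_1,\dots,x_n)$ is a $G$-bundle with a reduction to $B$ at each $x_j$; we call these reductions flags. A connection on it is allowed simple poles at the $x_j$, with residues in the corresponding Borel subalgebras. If the connection is dormant, the image of each residue in $\ft=\Lie T$ lies in $\{\mu:\mu^{[p]}=\mu\}=X/pX$. We call this image the \emph{exponent}. Let $N_g(\mu_1,\dots,\mu_n)$ be the length of the scheme of dormant connections with exponents $\mu_j$ on a general parabolic bundle. Put
\[\kappa(\lambda)=(-1)^{\sum_{\alpha>0}\lfloor-\alpha(\lambda)/p\rfloor}.\]
Since $\sum_{\alpha>0}\alpha$ takes even values on $X$, this sign depends only on $\lambda$ modulo $pX$.

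\begin{thmap}
For every smooth pointed curve of genus $g$,
\[N_g(\mu_1,\dots,\mu_n)=\kappa(\mu_1)\cdots\kappa(\mu_n)\;\varepsilon(b_{\mu_1}\cdots b_{\mu_n}\,h^g).\]
\end{thmap}

There are two steps. In genus zero we attach a Segre class to the stack of dormant connections, with constant term $N_0(\mu_1,\dots,\mu_n)$. Hecke modifications change the exponents. We show that they act on the Segre classes through the adjoints of the operators by which Aluffi and Mihalcea \cite{AM} generate the classes of Schubert cells. Weyl group actions on characteristic classes of this kind go back to Ginzburg \cite{Gi}. The second step is the following reduction to genus zero.

\begin{thmb}
The number $N_g(\mu_1,\dots,\mu_n)$ is finite, and is the same for all smooth pointed curves of genus $g$. Moreover
\[N_{g+1}(\mu_1,\dots,\mu_n)=\sum_{\nu\in X/pX}N_g(\mu_1,\dots,\mu_n,\nu,\nu^*).\]
\end{thmb}

Mochizuki \cite{Mo} and Wakabayashi \cite{Wa} counted dormant opers by degenerating the curve. Here the bundle is general, so its gluing at the node has to be degenerated as well. For this we use the interpolation of Drinfeld and Gaitsgory \cite{DG}.

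Theorem A has the following consequences.

\begin{thmc}
The ring $\sH_p\otimes\CC$ is semisimple. Each of its $p^r$ primitive idempotents $e$ has $\varepsilon(e)>0$, and
\[\deg V=\sum_e\varepsilon(e)^{1-g}.\]
For a fixed root system and genus, $\deg V$ agrees with a quasi-polynomial in $p$ at all sufficiently large primes.
\end{thmc}

Section \ref{sec:background} describes the ring $\sH$ and the stacks of connections. In Section \ref{sec:proof} we deduce Theorems A and A$'$ from Theorem B, which is proved independently in Section \ref{sec:degeneration}. Section \ref{sec:verlinde} contains the proof of Theorem C. In Section \ref{sec:examples} we evaluate the formula for $SL_2$, recovering Equation (\ref{eq:genus2}), and for $Sp_4$ in characteristic $3$, where the degree in genus two is $657$.

\section{Background}\label{sec:background}

We begin with the ring $\sH$. The affine Weyl group $\Waff=X\rtimes W$ acts on $X$, and we write $\tau_\lambda$ for translation by $\lambda$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots, $\theta$ the highest root, and $\alpha_0=-\theta$. The simple affine roots are the functions $a_0=1-\theta$ and $a_i=\alpha_i$ for $i\ge1$. The corresponding reflections are $s_0,\dots,s_r$.

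Let $R$ be the ring of polynomial functions on $X\otimes\QQ$, let $R_0$ be its local ring at the origin, and let $\KK$ be its fraction field. The group $\Waff$ acts on $\KK$ through $W$. The twisted group ring $\KK\rtimes\Waff$ acts on the group ring $\KK[X]=\bigoplus_\lambda\KK y^\lambda$ by $w(fy^\lambda)=w(f)\,y^{w(\lambda)}$.

Localization embeds the $T$-equivariant homology groups $\sH^T_{\Fl}$ and $\sH^T_{\Gr}$ of the affine flag variety and of $\Gr$ into $\KK\rtimes\Waff$ and $\KK[X]$. The fixed point given by $w\in\Waff$ has class $w$ in the first and $y^{w(0)}$ in the second. We use the following results of Kostant and Kumar \cite{KK} and of Peterson; see \cite[Lemma 3.3 and Theorem 4.4]{La}.
\begin{itemize}
\item $\sH^T_{\Fl}$ is the subring generated by $R$ and the elements $\delta_i=\alpha_i^{-1}(s_i-1)$. It is free over $R$ on the products $\delta_w$ taken along reduced words.
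\item $\sH^T_{\Gr}=\sH^T_{\Fl}(1)$ is free over $R$ on the $\delta_w(1)$ with $w$ minimal in $wW$.
\item $\sH^T_{\Gr}$ is a subring of $\KK[X]$, and its fibre at the origin is the ring $\sH$. The substitution $y^\lambda\mapsto\tau_\lambda$ carries it into $\sH^T_{\Fl}$.
\end{itemize}

Put
\[d_i=s_i+\delta_i=1+(1+\alpha_i)\delta_i .\]
The $d_i$ satisfy the Coxeter relations of $\Waff$. Indeed, each relation involves only a finite subgroup of $\Waff$, and for a finite Weyl group the $d_i$ are the simple reflections acting in the polynomial representation of the graded Hecke algebra \cite{Lu}. Thus $d_w$ is defined for every $w\in\Waff$. Note that $d_i(1)=1$ for $i\ge1$.

\begin{definition}\label{def:b}
For $\lambda\in X$ let $\bb_\lambda=d_w(1)\in\KK[X]$, where $w$ is any element with $w(0)=\lambda$. Let $b_\lambda$ be its image in $\sH$.
\end{definition}

The matrix expressing the $d_w$ in the $\delta_w$ is triangular, and its diagonal entries are equal to $1$ at the origin. So the $d_w$ and the $\bb_\lambda$ are bases of $R_0\otimes\sH^T_{\Fl}$ and $R_0\otimes\sH^T_{\Gr}$. To multiply in $\sH$, one expands $\bb_\lambda\bb_\mu$ in the $\bb_\nu$ and evaluates the coefficients at the origin.

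Let $\pi:\Fl\to\Fl_i$ be the $\PP^1$-bundle attached to $s_i$, and let $c=c_1(T_\pi)$. The weight of $T_\pi$ at the fixed point $w$ is $-w\alpha_i$. Checking on fixed points, one finds $\pi^*\pi_*\gamma=\gamma\delta_i$ and
\begin{equation}\label{eq:d}
\gamma\, d_i\;=\;\gamma+\pi^*\pi_*\big((1-c)\gamma\big)\;=\;(1+c)\,\pi^*\pi_*\gamma-\gamma .
\end{equation}
This holds equally in the localized equivariant Chow groups of the affine flag variety over $k$. Over $\CC$, the last expression is the effect on Chern--Schwartz--MacPherson classes of the operation $f\mapsto\pi^*\pi_*f-f$ on constructible functions \cite{Yo}. That operation takes the cell of $w$ to the cell of $ws_i$. Hence, as in \cite{AM}, $b_\lambda$ is the class described in the introduction. The proofs use only Definition \ref{def:b}.

\begin{lemma}\label{lem:j}
Let $\Waff$ act on the vector space $\sH$ by $w\,b_\lambda=b_{w(\lambda)}$. Multiplication by any element of $\sH$ is given by an element of $\QQ[\Waff]$. Multiplication by $b_{\theta^\vee}-1$ is given by $\sum_{i=0}^r n_i(s_i-1)$, where $n_0=1$ and $\theta^\vee=\sum_{i\ge1}n_i\alpha_i^\vee$.
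\end{lemma}
\begin{proof}
Lift the element to $\sH^T_{\Gr}$ and write its image in $\sH^T_{\Fl}$ as $\sum f_wd_w$ with $f_w\in R_0$. Its product with $\bb_\lambda$ is then $\sum f_w\bb_{w(\lambda)}$, which we evaluate at the origin.

The element $b_{\theta^\vee}-1$ lifts to $\delta_0(1)$, whose image in $\sH^T_{\Fl}$ is $\theta^{-1}(1-\tau_{\theta^\vee})$. By homogeneity this equals $\sum m_i\delta_i$ with $m_i\in\QQ$, plus terms $f\delta_w$ with $\ell(w)\ge2$ and $f(0)=0$. Applying it to $1\in\KK[X]$ gives $m_0=1$. Letting it act on the linear forms in $\KK$, where translations act trivially, gives $\sum m_i\alpha_i^\vee=0$. So $m_i=n_i$. Finally $\delta_i=(1+\alpha_i)^{-1}(d_i-1)$.
\end{proof}

We turn to connections. Let $(C;x_1,\dots,x_n)$ be a connected projective nodal curve with distinct smooth marked points, or a family of such curves. Let $\omega$ be the dualizing sheaf twisted by $\sum x_j$. Its dual is a sheaf of derivations, and has \'etale locally a generator $\partial$ with $\partial^p=\partial$. At a smooth point take $t\partial_t$, where the coordinate $t$ vanishes if the point is marked and is a unit otherwise. At a node with coordinates $t,t'$ take $t\partial_t-t'\partial_{t'}$.

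Let $\cB$ be the stack of parabolic bundles. It is smooth over the base. For a smooth curve it is irreducible \cite{DS}, of dimension $(g-1)\dim G+n\dim G/B$. For a scalar $\hbar$, an \emph{$\hbar$-connection} on a parabolic bundle is locally $\nabla=\hbar d+A$ with $A\in\fg\otimes\omega$, and has residues in the Borel subalgebras at the $x_j$. For $\hbar=0$ it is a Higgs field. The pairs $(\hbar,\nabla)$ on a given bundle form a vector space. These spaces form a cone $\cL\to\cB$, and the stack of lines $\PP(\cL)$ is projective over $\cB$. Its open part $\hbar\ne0$ is the stack of connections.

For $\mu=(\mu_1,\dots,\mu_n)$ let $Z_\mu$ be the closed substack of dormant connections with exponents $\mu_j$, and let $\overline Z_\mu$ be its closure in $\PP(\cL)$. The $p$-curvature extends to $\hbar$-connections as $\nabla_\partial^p-\hbar^{p-1}\nabla_\partial$; compare \cite{LaP}. This expression is homogeneous of degree $p$, and for a Higgs field it is the $p$-th power in $\fg$. Therefore
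\begin{equation}\label{eq:boundary}
\overline Z_\mu\cap\{\hbar=0\}\quad\text{consists of nilpotent Higgs fields.}
\end{equation}
A parabolic bundle is \emph{very stable} if it has no nonzero nilpotent Higgs field. Such bundles form an open substack $\cB^\circ\subset\cB$. Over $\cB^\circ$, the morphism $Z_\mu\to\cB$ is both affine and projective, hence finite.

The next three lemmas are of a standard kind. We include proofs in the generality we need.

\begin{lemma}\label{lem:local}
Let $\nabla$ be a dormant connection with exponent $\nu$ at a marked point, and let $t$ be a formal coordinate there. There is a trivialization over $k[[t]]$ in which the flag is $B$ and $\nabla_{t\partial_t}=t\partial_t+\nu$.
\end{lemma}
\begin{proof}
Write $\nabla_{t\partial_t}=t\partial_t+A(t)$ with $A(0)\in\fb$. Since $A(0)^{[p]}=A(0)$, the residue is semisimple, so it is $B$-conjugate to $\nu$. Suppose that $A=\nu+A_mt^m+\cdots$ with $m\ge1$. The coefficient of $t^m$ in the $p$-curvature gives $(m+\ad\nu)^{p-1}A_m=A_m$. Thus $A_m$ lies in the image of $m+\ad\nu$, and a gauge transformation congruent to $1$ modulo $t^m$ removes it.
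\end{proof}

Write $\cG\subset\ad E$ for the sheaf of sections which preserve the flags.

\begin{lemma}\label{lem:smooth}
For any family of pointed nodal curves, $Z_\mu$ is smooth over the base. For a smooth curve, all its components have dimension $\dim\cB$.

If at a marked point $y$ we omit the flag and allow any residue, the stack is still smooth, and $y$ contributes $\frac12\dim(G\cdot\Res_y\nabla)$ to its dimension in place of $\dim G/B$.
\end{lemma}
\begin{proof}
On an affine \'etale chart $U$, the derivation $\partial$ defines an action of the group scheme $\GG_m[p]$ which fixes the marked points. A dormant connection is a lift of this action to the parabolic bundle. The group scheme $\GG_m[p]$ is linearly reductive, and $G$ and $G/B$ are smooth. So, along a small extension of Artinian bases, an equivariant parabolic bundle on $U$ lifts, and any two lifts are isomorphic. The automorphisms of a lift are given by the sheaf $\cG^\nabla$ of horizontal sections, which is coherent on $C'$. The obstruction to a global lift lies in $H^2(C',\cG^\nabla)=0$. Hence the stack is smooth, of relative dimension $-\chi(\cG^\nabla)$.

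Suppose $C$ is smooth. The map $F^*\cG^\nabla\to\ad E$ is an isomorphism away from the marked points. In the trivialization of Lemma \ref{lem:local}, $\cG^\nabla$ is generated by $\ft$ and the elements $t^{m_\alpha}e_\alpha$, where the $e_\alpha$ are root vectors. Here $m_\alpha\equiv-\alpha(\nu)$ modulo $p$, with $0\le m_\alpha<p$ for $\alpha>0$ and $0<m_\alpha\le p$ for $\alpha<0$. In every case $m_\alpha+m_{-\alpha}=p$. So $\deg\cG^\nabla=-n\dim G/B$, and Riemann--Roch gives the dimension. At a point without a flag we have $0\le m_\alpha<p$ for all $\alpha$, so only the roots with $\alpha(\nu)\ne0$ contribute.
\end{proof}

The following bound is due to Laumon \cite{Lau} and Faltings \cite{Fa} in characteristic zero without marked points. It is here that $p$ must be very good.

\begin{lemma}\label{lem:nilp}
For a smooth pointed curve, the stack of parabolic bundles with a nilpotent Higgs field has dimension at most $\dim\cB$. Consequently the nilpotent locus in $\PP(\cL)$ has dimension less than $\dim\cB$, and $\cB^\circ$ is dense.
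\end{lemma}
\begin{proof}
We use these facts, valid in very good characteristic \cite[\S\S2 and 5]{Ja}. The Lie algebra $\fg$ has a nondegenerate invariant form. There are finitely many nilpotent orbits, and their orbit maps are separable. A cocharacter associated with a nilpotent element $e$ gives a grading $\fg=\bigoplus\fg_i$ and a parabolic subgroup $P$ with Lie algebra $\fg_{\ge0}$. The subgroup $P$ depends only on the line through $e$ and contains the centralizer of $e$, and $P\cdot e$ is dense in $\fg_{\ge2}$. It follows that $\ad e$ maps $\fg_{\ge0}$ onto $\fg_{\ge2}$, and $\fg_{-1}$ injectively into $\fg_1$.

The invariant form identifies $\cG'=\cG^\vee\otimes\Omega_C$ with the sheaf of Higgs fields whose residues are nilpotent. Let $\varphi\in H^0(\cG')$ be nilpotent, lying generically in the orbit of $e$. The morphism $G\cdot e\to G/P$ gives a reduction of $E$ to $P$ at the generic point, and this extends over $C$. The reduction filters $\cG$ and $\cG'$ by subbundles, and $\varphi\in H^0(\cG'_{\ge2})$. This works over any algebraically closed extension of $k$. So it suffices to bound the dimension of the stack of the following data: a $P$-bundle, flags in prescribed $P$-orbits, and a section $\varphi$ of $\cG'_{\ge2}$ lying generically in $P\cdot e$.

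As in \cite{BR}, deformations of these data are governed by the complex
\[\ad\varphi:\cG_{\ge0}\to\cG'_{\ge2}.\]
Its cokernel is torsion, so its second hypercohomology vanishes. The stack is therefore smooth of dimension $\chi(\cG'_{\ge2})-\chi(\cG_{\ge0})$. The bundle $\cG'_{\ge2}$ is Serre dual to $\cG/\cG_{\ge-1}$, so this dimension is
\[-\chi(\cG)+\chi(\cG_{\ge-1}/\cG_{\ge0}).\]
The first term is $\dim\cB$. The second is at most zero, because $\ad\varphi$ embeds $\cG_{\ge-1}/\cG_{\ge0}$ with torsion cokernel into its Serre dual $\cG'_{\ge1}/\cG'_{\ge2}$.
\end{proof}

\section{The proof of Theorem A}\label{sec:proof}

In this section the curve is smooth. By Lemmas \ref{lem:smooth} and \ref{lem:nilp}, the morphism $Z_\mu\to\cB$ is finite and flat over the dense open substack $\cB^\circ$. Its degree there is $N_g(\mu)$.

We use Chow groups with rational coefficients. The stacks of bundles below are unions of open smooth quotient stacks, and a class will mean a compatible system of classes on these, in the sense of \cite{EG}. Let $q:\PP(\cL)\to\cB$ be the projection and $\eta=c_1(\mathcal O(1))$. Define the Segre class
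\[\sigma_\mu=q_*\big((1+\eta)^{-1}\cap[\overline Z_\mu]\big)\in\prod_{m\ge0}A^m(\cB).\]
Its component of degree zero is $N_g(\mu)$.

Fix one of the marked points, say $x_1$, and a formal coordinate $t$ there. Let $\widehat\cB$ classify bundles with flags at the other points and a trivialization over the formal disc at $x_1$. The loop group $G((t))$ acts on $\widehat\cB$ by regluing, and $\cB=\widehat\cB/I$, where $I$ is the Iwahori subgroup. For $0\le i\le r$ let $P_i\supset I$ be the minimal parahoric subgroup attached to $s_i$. Then $\cB_i=\widehat\cB/P_i$ is a smooth algebraic stack \cite{He}, and
\[\pi:\cB\to\cB_i\]
is a $\PP^1$-bundle. With $c=c_1(T_\pi)$, put
\[D_i\sigma=\sigma+(1-c)\,\pi^*\pi_*\sigma .\]
We let $s_i$ act on $\mu$ through the entry $\mu_1$.

\begin{proposition}\label{prop:reflection}
If $a_i(\mu_1)\ne0$ in $\ZZ/p$, then $\sigma_{s_i\mu}=-D_i\sigma_\mu$. If $a_i(\mu_1)=0$, then $\sigma_{s_i\mu}=D_i\sigma_\mu$.
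\end{proposition}
\begin{proof}
Over $\widehat\cB$, an $\hbar$-connection defined away from $x_1$ gives an element
\[\xi=\nabla_{t\partial_t}=\hbar\,t\partial_t+A(t),\qquad A\in\fg((t)).\]
Regluing acts on $\xi$ by the adjoint action. We identify $\Waff$ with the Weyl group of $G((t))$ in such a way that $\Ad(w)(t\partial_t+\nu)=t\partial_t+w(\nu)$.

The condition $A\in\Lie I$ defines $\cL$. The weaker condition $A\in\Lie P_i$ defines a cone $\cL_i$ over $\cB_i$. Both $P_i$ and loop rotation act on $P_i/I=\PP^1$, so a point of $\cL_i$ gives a vector field on the corresponding fibre of $\pi$. We obtain a section $\rho$ of the line bundle $T_\pi\otimes\mathcal O(1)$ on $\PP(\cL_i)\times_{\cB_i}\cB$. Its zero scheme is $\PP(\cL)$.

At a point of $Z_\mu$ we may assume $\xi=t\partial_t+\mu_1$, by Lemma \ref{lem:local}. The vector field is then $\pm a_i(\mu_1)\,z\partial_z$, where $z=0$ is the given point $I$ and $z=\infty$ is $s_iI$. The exponent at $z=\infty$ is $s_i\mu_1$.

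Suppose $a_i(\mu_1)=0$, so that $s_i\mu=\mu$. Then the vector field vanishes on the whole fibre. The exponent is locally constant, so the whole fibre lies in $Z_\mu$. Being reduced, $Z_\mu$ is the preimage of a closed substack over $\cB_i$, and so is $\overline Z_\mu$. Thus $\sigma_\mu$ is pulled back from $\cB_i$, and $\pi_*\sigma_\mu=0$. This is the second assertion.

Suppose $a_i(\mu_1)\ne0$. Then $s_i\mu\ne\mu$, since coroots are primitive in $X$. The vector field has two simple zeros, one in $Z_\mu$ and one in $Z_{s_i\mu}$. Hence both stacks map isomorphically onto the same open and closed substack $Y$ of the stack of dormant connections over $\cB_i$. Let $\overline Y$ be its closure in $\PP(\cL_i)$; it has pure dimension $\dim\cB$.

On $\overline Y\times_{\cB_i}\cB$, the section $\rho$ cuts out a Cartier divisor of pure dimension $\dim\cB$. Where $\hbar\ne0$, this divisor is $Z_\mu\sqcup Z_{s_i\mu}$. Where $\hbar=0$, it consists of points of $\PP(\cL)$ which are nilpotent, for the same reason as in (\ref{eq:boundary}). By Lemma \ref{lem:nilp} no component lies there. Therefore
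\begin{equation}\label{eq:divisor}
[\overline Z_\mu]+[\overline Z_{s_i\mu}]=(c+\eta)\cap[\overline Y\times_{\cB_i}\cB].
\end{equation}

Let $q_i:\overline Y\to\cB_i$ be the projection. Since $\overline Z_\mu\to\overline Y$ is proper and birational,
\[q_{i*}\big((1+\eta)^{-1}\cap[\overline Y]\big)=\pi_*\sigma_\mu .\]
Since $\dim\overline Y>\dim\cB_i$ we have $q_{i*}[\overline Y]=0$, and hence
\[q_{i*}\big(\eta(1+\eta)^{-1}\cap[\overline Y]\big)=-\pi_*\sigma_\mu .\]
Multiplying Equation (\ref{eq:divisor}) by $(1+\eta)^{-1}$ and pushing forward to $\cB$ now gives
\[\sigma_\mu+\sigma_{s_i\mu}=(c-1)\,\pi^*\pi_*\sigma_\mu .\qedhere\]
\end{proof}

\begin{corollary}\label{cor:translate}
Let $\lambda\in X$, and let $\tau_\lambda=s_{i_1}\cdots s_{i_l}$ be a reduced word. Then
\[\sigma_{(\lambda,\mu_2,\dots,\mu_n)}=\kappa(\lambda)\,D_{i_1}\cdots D_{i_l}\,\sigma_{(0,\mu_2,\dots,\mu_n)}.\]
\end{corollary}
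\begin{proof}
Apply Proposition \ref{prop:reflection} $l$ times. Put $\beta_m=a_{i_m}\circ s_{i_{m+1}}\cdots s_{i_l}$. The length $l$ is even, so the total sign is the parity of the number of $m$ with $p\mid\beta_m(0)$. The hyperplanes $\beta_m=0$ are those which separate the fundamental alcove from its translate by $-\lambda$. For a root $\alpha>0$, exactly $|\lfloor-\alpha(\lambda)/p\rfloor|$ of them have the form $\alpha=pj$ with $j\in\ZZ$.
\end{proof}

\begin{proposition}\label{prop:genus0}
For $\lambda_1,\dots,\lambda_n\in X$,
\[N_0(\lambda_1,\dots,\lambda_n)=\kappa(\lambda_1)\cdots\kappa(\lambda_n)\,\varepsilon(b_{\lambda_1}\cdots b_{\lambda_n}).\]
\end{proposition}
\begin{proof}
Let $C=\PP^1$. For $n\le1$ the trivial bundle has no nonzero Higgs field, and its only connection is $d$. This proves the formula in these cases.

In general, a dormant connection with exponent $0$ has no pole, by Lemma \ref{lem:local}. So $\sigma_{(0,\dots,0)}$ is pulled back from a class $\sigma$ on $\Bun_G(\PP^1)$, namely the Segre class for $n=0$. Regluing the trivial bundle at the marked points gives a morphism
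\[\iota:[\Fl^{\,n}/T]\to\cB,\]
where $\Fl=G((t))/I$ is now taken over $k$, and $T$ acts diagonally. The $\PP^1$-bundle structures on each factor are pulled back from those on $\cB$. For a class $\sigma'$ on $\cB$ and an equivariant cycle class $\gamma$ on a product of Schubert varieties, let $\langle\sigma',\gamma\rangle$ be the equivariant integral of $\iota^*\sigma'\cap\gamma$. It lies in the completion $\widehat R$ of $R$ at the origin.

If $\gamma$ is the class of the base point, then $\langle\sigma_\mu,\gamma\rangle$ has constant term $N_0(\mu)$. By the projection formula and Equation (\ref{eq:d}), $\langle D_i\sigma',\gamma\rangle=\langle\sigma',\gamma d_i\rangle$. Applying Corollary \ref{cor:translate} at each marked point, we find that $\prod\kappa(\lambda_j)\cdot N_0(\lambda_1,\dots,\lambda_n)$ is the constant term of
\begin{equation}\label{eq:pairing}
\langle\sigma,\;d_{\tau_{\lambda_1}}\boxtimes\cdots\boxtimes d_{\tau_{\lambda_n}}\rangle .
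\end{equation}

We evaluate this by localization. At a fixed point $(w_1,\dots,w_n)$, the morphism $BT\to\Bun_G(\PP^1)$ classifies a $T$-bundle on $\PP^1$ with its tautological action of $T$. A $T$-bundle on $\PP^1$ is determined by its degree, so this morphism depends only on $\nu=\sum w_j(0)$. Write $\Sigma(y^\nu)\in\widehat R$ for the pull-back of $\sigma$ along it, and extend $\Sigma$ to a $\KK$-linear map $\KK[X]\to\KK\otimes_R\widehat R$. The map $\Sigma$ does not depend on $n$, and (\ref{eq:pairing}) equals
\[\Sigma(\bb_{\lambda_1}\cdots\bb_{\lambda_n}).\]
By the case $n=1$, each $\Sigma(\bb_\nu)$ lies in $\widehat R$ and has constant term $\varepsilon(b_\nu)$. Expand the product in the $\bb_\nu$, with coefficients in $R_0$, and take constant terms.
\end{proof}

\begin{corollary}\label{cor:ideal}
The number $\varepsilon(b_\lambda b_\nu)$ is $1$ if $\nu\equiv\lambda^*$ modulo $pX$, and $0$ otherwise. The elements $b_\lambda-b_{\lambda+p\nu}$ span an ideal of $\sH$.
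\end{corollary}
\begin{proof}
Give the trivial bundle on $\PP^1$ the flag $B$ at $0$ and the opposite flag $B^-$ at $\infty$. Its $\hbar$-connections are $\hbar d+A\,dt/t$ with $A\in\ft$, so it is very stable. The dormant connections form the reduced scheme $A^{[p]}=A$, and they have exponents $(A,A^*)$. As $\kappa(\lambda^*)=\kappa(\lambda)$, Proposition \ref{prop:genus0} gives the first claim. It follows that the span in question is the kernel of the bilinear form $(a,a')\mapsto\varepsilon(aa')$, and this kernel is an ideal.
\end{proof}

\begin{proof}[Proof of Theorems A and A$'$]
Applying Theorem B $g$ times, we get
\[N_g(\mu_1,\dots,\mu_n)=\sum_{\nu_1,\dots,\nu_g\in X/pX}N_0(\mu_1,\dots,\mu_n,\nu_1,\nu_1^*,\dots,\nu_g,\nu_g^*).\]
Substitute Proposition \ref{prop:genus0} and use $\kappa(\nu)\kappa(\nu^*)=1$. This gives Theorem A$'$. The case $n=0$, together with Corollary \ref{cor:ideal}, is Theorem A.
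\end{proof}

Now let $\widetilde G$ be any connected reductive group. The components of $\Bun_{\widetilde G}$ are indexed by $\pi_1(\widetilde G)$, and $V$ sends the component $d$ to the component $pd$.

\begin{corollary}\label{cor:reductive}
Let $z$ be the dimension of the centre of $\widetilde G$. Let $G_1,\dots,G_m$ be the simply connected covers of its simple factors, and suppose that $p$ is very good for each. Let $\varpi_j$ be the dominant coweight, minuscule or zero, which represents the image of $pd$ in $\pi_1(G_j^{\mathrm{ad}})$. Then the degree of $V$ on the component $d$ is
\[p^{gz}\prod_{j=1}^mN_g^{G_j}(\varpi_j).\]
\end{corollary}

Here $\varpi_j$ defines an element of $X/pX$ because the index of the coroot lattice in the coweight lattice is prime to $p$.

\begin{proof}
The group $\pi_1(\widetilde G)$ has no $p$-torsion. So we are counting all dormant connections on a general bundle in the component $pd$. An \'etale central isogeny induces an \'etale map of stacks of bundles, and does not change the scheme of dormant connections. The isogeny $\widetilde G\to\GG_m^z\times\prod G_j^{\mathrm{ad}}$, whose first component is the abelianization, is \'etale. By Equation (\ref{eq:torus}) we are reduced to a simple adjoint group.

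Add a marked point with exponent $0$, which does not change the count. The elements of length zero in the extended affine Weyl group normalize $I$. So they act on $\cB$ and on dormant connections by regluing, and they permute the components of $\cB$ simply transitively. The one which takes the component $pd$ to the neutral component takes the exponent $0$ to $\varpi$ or to $\varpi^*$, according to the sign convention for degrees. On the neutral component we may pass to the simply connected group. Finally $N_g(\varpi^*)=N_g(\varpi)$, since $*$ is induced by an automorphism of $(G,B,T)$.
\end{proof}

\section{Degeneration and factorization}\label{sec:degeneration}

\begin{proposition}\label{prop:constant}
Consider a family of pointed nodal curves over a smooth irreducible variety $S$, with smooth generic fibre. Then $Z_\mu\to\cB$ is finite and flat of constant degree over $\cB^\circ$.
\end{proposition}
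\begin{proof}
The stack $\cB$ is smooth over $S$ with irreducible generic fibre, so it is irreducible. By Lemma \ref{lem:smooth}, $Z_\mu$ is smooth over $S$. Hence each of its components meets the generic fibre and has dimension $\dim\cB$. A finite morphism between smooth stacks of the same dimension is flat.
\end{proof}

By Lemma \ref{lem:nilp}, $\cB^\circ$ meets the fibre over every smooth curve. The moduli stack of smooth pointed curves of genus $g$ is smooth and connected \cite{DM}. This proves the first sentence of Theorem B. Nodal curves can be smoothed, so the proposition also shows that $N_g(\mu)$ can be computed from any very stable parabolic bundle on a nodal curve of arithmetic genus $g$.

It remains to degenerate the gluing at a node. Fix a regular dominant cocharacter $\gamma:\GG_m\to T$. For $s\ne0$ let $\Lambda_s\subset\fg\times\fg$ be the graph of $\Ad\gamma(s)$. Looking at one root space at a time, we see that these graphs extend to a vector subbundle $\Lambda\subset\fg\times\fg\times\mathbb A^1$, with
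\[\Lambda_0=\fb\times_\ft\fb^- .\]
The scheme $\{A\in\fg:A^{[p]}=A\}=\Hom(\GG_m[p],G)$ is smooth, as is the corresponding scheme for $B$ \cite[Expos\'e XI]{SGA3}. The first is a finite disjoint union of closed orbits $G\cdot\nu$ with $\nu\in X/pX$. The second is the disjoint union of the orbits $B\cdot\nu$ over all $\nu\in X/pX$. The next lemma is a case of the construction in \cite{DG}.

\begin{lemma}\label{lem:interpolation}
Let $O$ be one of these $G$-orbits. Then $\widetilde O=\Lambda\cap(O\times O\times\mathbb A^1)$ is smooth over $\mathbb A^1$, of relative dimension $\dim O$.
\end{lemma}
\begin{proof}
The fibres over $s\ne0$ are copies of $O$. The fibre over $0$ is
\[\coprod_{\nu\in O\cap\ft}(B\cdot\nu)\times(B^-\cdot\nu),\]
which is also smooth of dimension $\dim O$. So it suffices to prove flatness.

Let $u\in B$ and $u^-\in B^-$ be unipotent. The point
\[\Big(\Ad\big(u\,\gamma(s)^{-1}u^-\gamma(s)\big)\nu,\ \ \Ad\big(\gamma(s)u\gamma(s)^{-1}\,u^-\big)\nu\Big)\]
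lies in $\widetilde O_s$, and tends to $(\Ad(u)\nu,\Ad(u^-)\nu)$ as $s\to0$. Thus the closure of the part over $s\ne0$ contains every point of $\widetilde O_0$. Since $\widetilde O_0$ is reduced, it equals the special fibre of this closure. The closure is flat, so its ideal $J$ in $\widetilde O$ satisfies $J=sJ$. A power of $s$ kills $J$, so $J=0$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $C$ be smooth of genus $g$, with marked points $x_1,\dots,x_n,y,y'$, and let $E$ be a very stable parabolic bundle on it. Trivialize the fibres at $y$ and $y'$ so that the flags are $B$ and $B^-$. Let $Q\to\mathbb A^1$ be the scheme of pairs $(s,\nabla)$ as follows. The connection $\nabla$ on $E$ is dormant, preserves the flag at each $x_j$ with exponent $\mu_j$, and has simple poles at $y$ and $y'$ with
\[(\Res_y\nabla,\,-\Res_{y'}\nabla)\in\Lambda_s .\]

For $s=0$ this condition says that $\nabla$ preserves the flags at $y$ and $y'$, with exponents $\nu$ and $\nu^*$ for some $\nu$. Thus $Q_0$ has length $\sum_\nu N_g(\mu,\nu,\nu^*)$. For $s\ne0$, identify $y$ with $y'$ and glue the fibres of $E$ by $\gamma(s)$. This gives a parabolic bundle $E_s$ on a nodal curve of genus $g+1$, and $Q_s$ is the fibre of $Z_\mu$ over $E_s$.

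The lines of nilpotent Higgs fields on $E$ which preserve the flags at the $x_j$ and satisfy the residue condition form a projective scheme over $\mathbb A^1$. Its fibre over $0$ is empty, because $E$ is very stable. So it is empty over a neighbourhood $S$ of $0$. Over $S$ the scheme $Q$ is finite, as in (\ref{eq:boundary}). For $s\in S\setminus\{0\}$ the bundle $E_s$ is very stable, so $Q_s$ has length $N_{g+1}(\mu)$.

It remains to show that $Q$ is flat over $S$. Let $\cB^\flat$ be the stack of bundles on $C$ with flags at the $x_j$ and trivializations of the fibres at $y$ and $y'$. Choose a smooth chart $U\to\cB^\flat$, of dimension $m$, with a point mapping to $E$. The scheme $Q$ is a disjoint union of pieces on which $\Res_y\nabla$ and $-\Res_{y'}\nabla$ both lie in a given orbit $O$. Let $Z^\flat\to U$ be the scheme of dormant connections with exponents $\mu_j$ at the $x_j$ and with these two residues in $O$. By Lemma \ref{lem:smooth} it is smooth of dimension $m+\dim O$. By Lemma \ref{lem:interpolation}, $Z^\flat\times\widetilde O$ is smooth of dimension
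\[m+2\dim O+1 .\]
Our piece of $Q$ is locally cut out of this product by $m+2\dim O$ equations. Of these, $m$ fix the point of $U$, and the others equate the two maps to $O\times O$. Being finite over $S$, the piece is therefore a local complete intersection of pure dimension one. A Cohen--Macaulay curve which is finite over a smooth curve is flat over it.
\end{proof}

\section{The Verlinde formula and the dependence on $p$}\label{sec:verlinde}

The diagram automorphism $-w_0$ permutes the $d_i$, so $b_\lambda\mapsto b_{\lambda^*}$ is a ring automorphism of $\sH$. Let $a\mapsto a^\dagger$ be its antilinear extension to $\sH_p\otimes\CC$. By Corollary \ref{cor:ideal}, $\varepsilon(a\,a'^\dagger)$ is the Hermitian form for which the $b_\mu$ are orthonormal. Multiplication by $a^\dagger$ is adjoint to multiplication by $a$. Thus the multiplication operators are normal and commute. It follows that the ring is semisimple, and that its primitive idempotents satisfy $e^\dagger=e$ and $\varepsilon(e)=\|e\|^2>0$.

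The element $h$ is the sum of the products of the members of two bases which are dual for the form $\varepsilon(aa')$. Such a sum is independent of the bases, so $h=\sum_e e/\varepsilon(e)$. Theorem A becomes
\begin{equation}\label{eq:verlinde}
\deg V=\sum_e\varepsilon(e)^{1-g}.
\end{equation}

We now group the terms in a way that is independent of $p$. Let $\check T=\Hom(X,\CC^\times)$. To $a=\sum a_\lambda b_\lambda$ attach the function $\hat a(\zeta)=\sum a_\lambda\zeta^\lambda$ on $\check T$. The elements $a$ for which $\hat a$ vanishes on an orbit $W\zeta$ form a $\Waff$-stable subspace of $\sH\otimes\CC$, hence an ideal by Lemma \ref{lem:j}. Call the quotient $\sH_\zeta$, and put $\varepsilon_\zeta(a)=\sum_{\zeta'\in W\zeta}\hat a(\zeta')$. Fourier inversion on $X/pX$ gives
\begin{equation}\label{eq:fourier}
\sH_p\otimes\CC=\prod_{\zeta\in\check T[p]/W}\sH_\zeta,\qquad\varepsilon=p^{-r}\sum_\zeta\varepsilon_\zeta .
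\end{equation}
For $\zeta\in\check T[p]$, Corollary \ref{cor:ideal} then says that
\begin{equation}\label{eq:form}
\varepsilon_\zeta(aa')=\sum_{\zeta'\in W\zeta}\hat a(\zeta')\,\hat a'(w_0\zeta').
\end{equation}
Whenever Equation (\ref{eq:form}) holds, the form $\varepsilon_\zeta(aa')$ on $\sH_\zeta$ is nondegenerate. In that case let $h_\zeta$ be the sum of the products of dual bases, and put $f_g(\zeta)=\varepsilon_\zeta(h_\zeta^g)$. This definition does not involve $p$. By Equation (\ref{eq:fourier}) the image of $h$ in $\sH_\zeta$ is $p^rh_\zeta$, so
\begin{equation}\label{eq:torsion}
\deg V=p^{r(g-1)}\sum_{\zeta\in\check T[p]/W}f_g(\zeta).
\end{equation}

\begin{lemma}\label{lem:regular}
Let $W'\subset W$ be a subgroup, $\check T'$ the identity component of its fixed locus, and $U\subset\check T'$ the open set where the stabilizer is exactly $W'$. Then $f_g$ is defined and regular on $U$.
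\end{lemma}
\begin{proof}
Both sides of Equation (\ref{eq:form}) are regular functions on $U$. They agree at the points of $U$ killed by some very good prime, and these points are Zariski dense. So they agree on $U$. Evaluation at the points $w\zeta$, for $w\in W/W'$, makes the $\sH_\zeta$ into a vector bundle of algebras over $U$ with a nondegenerate form. Hence $h_\zeta$ is a regular section.
\end{proof}

\begin{proof}[Proof of Theorem C]
Only the last sentence remains. For large $p$, every $p$-torsion point of $\check T$ with stabilizer $W'$ lies in $\check T'$. So the sum in Equation (\ref{eq:torsion}) is a fixed linear combination of the sums of $f_g$ over the $p$-torsion points of the sets $U$.

A nonempty $U$ is the complement in $\check T'$ of finitely many proper closed subgroups. By Lemma \ref{lem:regular}, $f_g$ is a linear combination of functions $\chi_0/\prod_{j=1}^m(1-\chi_j)$. Here the $\chi_j$ are characters, and the kernels of $\chi_1,\dots,\chi_m$ are the removed subgroups of codimension one, with repetitions. For $v^p=1$, the expression
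\[\psi(v)=\frac1p\sum_{a=0}^{p-1}\Big(\frac{p-1}2-a\Big)v^a\]
equals $1/(1-v)$ if $v\ne1$, and $0$ if $v=1$. Apply inclusion and exclusion to the subgroups of higher codimension, and replace subgroups by their identity components, as we may for large $p$. We are left with sums over subtori $\check T''$ of the form
\[\sum_{\zeta\in\check T''[p]}\chi_0(\zeta)\prod_{j=1}^m\psi(\chi_j(\zeta))
=p^{\dim\check T''-m}\sum_{(a_j)}\prod_{j=1}^m\Big(\frac{p-1}2-a_j\Big).\]
On the right, $0\le a_j\le p-1$, and $\chi_0+\sum a_j\chi_j=p\chi$ for some character $\chi$ of $\check T''$, in additive notation. The possible $\chi$ lie in a finite set independent of $p$. For each of them we are summing a polynomial over the lattice points of a rational polytope, whose defining conditions have constant terms affine in $p$. Such a sum is a quasi-polynomial for large $p$ \cite{BV}.

Thus, on each residue class modulo some fixed integer, $\deg V$ is eventually a Laurent polynomial in $p$. A Laurent polynomial which takes integer values at infinitely many integers has no terms of negative degree.
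\end{proof}

\section{Examples}\label{sec:examples}

Identify $\sH_p\otimes\CC$ with the space of functions on $X/pX$, using the basis $b_\mu$. By Lemma \ref{lem:j}, the primitive idempotents are eigenvectors of the symmetric operator
\[\Delta=\sum_{i=0}^rn_is_i .\]
If $\phi$ is a nonzero multiple of $e$, then $\varepsilon(e)=|\phi(0)|^2/\|\phi\|^2$. So when $\Delta$ has simple spectrum on each $\sH_\zeta$, Equation (\ref{eq:verlinde}) can be evaluated by diagonalizing this one matrix.

\begin{example}
Let $G=SL_2$ and let $p$ be odd. Then $X=\ZZ$ and $\Delta\phi(m)=\phi(1-m)+\phi(-m)$. The functions
\[\phi_j(m)=\cos\frac{(4m-1)\pi j}{2p},\qquad0\le j<p,\]
have the distinct eigenvalues $2\cos(\pi j/p)$. We have $\|\phi_0\|^2=p$, and $\|\phi_j\|^2=p/2$ for $j>0$. So on every curve of genus $g$,
\[\deg V=p^{g-1}\Bigg(1+\sum_{j=1}^{p-1}\Big(2\cos^2\frac{\pi j}{2p}\Big)^{1-g}\Bigg).\]
For $g=2$ this is $(p^3+2p)/3$, as in Equation (\ref{eq:genus2}). For $g=3$ it is $(2p^6+5p^4+38p^2)/45$.
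\end{example}

\begin{example}
Let $G=Sp_4$ and $p=3$. Then $X=\ZZ^2$ and
\[\Delta\phi(m,m')=\phi(1-m,m')+\phi(m',m)+\phi(m,-m').\]
Let $v$ be a primitive cube root of unity. There are three orbits in $\check T[3]$, of sizes $1$, $4$ and $4$. Diagonalizing $\Delta$ on each $\sH_\zeta$ gives the following, where $x$ denotes the eigenvalue.
\[
\begin{array}{c|l|l}
\zeta&\text{equation for }x&\varepsilon(e)^{-1}\\ \hline
(1,1)&x=3&9\\
(v,1)&x(x-2)(x^2-2x-2)=0&36-12x\\
(v,v)&x=1&6\\
(v,v)&x^3-x^2-5x+3=0&42x^2-132x+72
\end{array}
\]
The degree in genus $g$ is the sum of the $(g-1)$-st powers of these nine numbers. In genus two it is $9+96+6+546=657$, and in genus three it is $284769$.
\end{example}

\begin{remark}
Similar rings occur in conformal field theory at fractional level. For $SL_2$, the multiplication table of $\sH$ is, up to signs, the $\mathfrak{osp}(1|2)$ rule of Feigin and Malikov \cite{FM}. Furlan, Ganchev and Petkova \cite{FGP} describe fusion rules for $\widehat{\mathfrak{sl}}_3$ by a commutative subring of the group ring of the extended affine Weyl group, which resembles Lemma \ref{lem:j}. We have not used these comparisons.
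\end{remark}

\end{document}
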